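\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Dh}{\mathcal{D}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Qh}{\mathcal{Q}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\Uh}{\mathcal{U}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\au}{\approx_{\mathrm{a.u.}}}

\newcounter{para}[section]
\renewcommand{\thepara}{\thesection.\arabic{para}}
\newcommand{\bn}{\par\bigskip\noindent\refstepcounter{para}\thepara\ }
\newenvironment{stmt}[1]{\noindent{\sc #1:}\ \itshape\ignorespaces}{\par}
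\newenvironment{nproof}{\par\medskip\noindent{\sc Proof:}\ \ignorespaces}{\mbox{}\hfill\rule[-.2ex]{.25em}{1.8ex}\par}

\title[$\Dh$-stability and a local-to-global principle]{$\Dh$-stability and a local-to-global principle for the Jiang--Su algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}

\begin{abstract}
Let $\Dh$ be a stably finite strongly self-absorbing $C^*$-algebra. We show that a separable $C^*$-algebra $A$ absorbs $\Dh$ if and only if $A$ absorbs the Jiang--Su algebra $\Zh$ and $A\otimes\Oh_\infty$ absorbs $\Dh$. For nuclear $A$, the second condition says that every ideal $I$ of $A$ is $\KK$-equivalent to $I\otimes\Dh$. We assume neither simplicity, nor a unit, nor the UCT. These results are instances of a general principle: a nondegenerate embedding between separable $\Zh$-stable $C^*$-algebras is approximately unitarily equivalent to an isomorphism as soon as this holds after tensoring with $\Oh_\infty$ and after tensoring with the Razak--Jacelon algebra $\Wh$. Combined with a recent preprint classifying $\Wh$-stable algebras, the principle extends Schafhauser's $\KK$-rigidity theorem to all separable nuclear $\Zh$-stable $C^*$-algebras.
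\end{abstract}

\maketitle

\section{Introduction}

Most classification theorems for nuclear $C^*$-algebras require the algebras in question to absorb some fixed algebra tensorially. Toms and Winter isolated what the usual tensor factors have in common (\cite{TW}). They called a separable unital $C^*$-algebra $\Dh\ncong\C$ strongly self-absorbing if the embedding $\id_\Dh\otimes\be:\Dh\to\Dh\otimes\Dh$ is approximately unitarily equivalent to an isomorphism. They characterised the separable $\Dh$-stable algebras, i.e., those with $A\cong A\otimes\Dh$, by means of sequence algebras, and deduced that this class is closed under hereditary subalgebras, quotients, inductive limits and extensions.

Much has been added since. Winter proved that every such $\Dh$ absorbs the Jiang--Su algebra $\Zh$ (\cite{Wi1}), which makes the $\K_1$-injectivity hypothesis of \cite{TW} redundant. The examples listed in \cite{TW} are the only ones satisfying the Universal Coefficient Theorem (\cite{TWW}), and $\Dh$-stability of a $\Ch(X)$-algebra can be tested on its fibres when $X$ is finite-dimensional (\cite{HRW}). By Winter's theorem $\Zh$-stability is necessary for $\Dh$-stability, and one would like to know exactly what else is needed. For nuclear algebras the answer is known at two opposite ends. Gabe showed that a separable, nuclear, $\Oh_\infty$-stable algebra is $\Dh$-stable if and only if each of its ideals $I$ is $\KK$-equivalent to $I\otimes\Dh$ (\cite{G1}, building on \cite{DM} and on Kirchberg's classification theorem). Schafhauser showed that unital, simple, separable, nuclear, $\Zh$-stable algebras are isomorphic if some unital embedding between them is invertible in $\KK$-theory and on traces (\cite{S}); applied to $A\to A\otimes\Dh$, this settles the unital simple case. The first result allows ideals but no traces, and the second allows traces but no ideals.

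In this paper we allow both, and we also dispense with nuclearity. Let $\Dh$ be stably finite. We prove that \emph{a separable $C^*$-algebra $A$ is $\Dh$-stable if and only if $A$ is $\Zh$-stable and $A\otimes\Oh_\infty$ is $\Dh$-stable} (Theorem \ref{D-stable}). It follows that \emph{a separable nuclear $C^*$-algebra is $\Dh$-stable if and only if it is $\Zh$-stable and each of its ideals $I$ is $\KK$-equivalent to $I\otimes\Dh$} (Theorem \ref{D-nuclear}). Since purely infinite $\Dh$ are already covered by Gabe's theorem, this completes the characterisation for all strongly self-absorbing $\Dh$ and all separable nuclear $A$. Examples show that neither $\Zh$-stability nor nuclearity can be omitted from the second statement, and that ideals cannot be replaced by simple subquotients.

The reason behind these results has little to do with $\Dh$. We show that \emph{a nondegenerate embedding $\varphi$ between separable $\Zh$-stable $C^*$-algebras is approximately unitarily equivalent to an isomorphism if and only if both $\varphi\otimes\id_{\Oh_\infty}$ and $\varphi\otimes\id_\Wh$ are} (Theorem \ref{local-global} and Corollary \ref{local-global-maps}); here $\Wh$ is the Razak--Jacelon algebra. The proof has two ingredients. One is a five lemma for one-sided intertwinings, which carries the extension theorem of \cite{TW} over from the embedding $A\to A\otimes\Dh$ to arbitrary embeddings. The other is a unital extension of $\Oh_\infty$ by $\Wh$ which has approximate unital representations on matrix algebras of all large sizes.

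In the last section we apply the principle to classification. A nondegenerate $*$-homomorphism between separable nuclear $\Zh$-stable $C^*$-algebras turns out to be approximately unitarily equivalent to an isomorphism precisely if it is bijective on lower semicontinuous traces and a $\KK$-equivalence on each ideal (Theorem \ref{rigidity}). This removes simplicity and the unit from Schafhauser's theorem. Its proof uses the classification of $\Wh$-stable algebras from the recent preprint \cite{OA}; no other result below depends on that preprint. We do not decide whether there are strongly self-absorbing algebras outside the UCT class.

Several of our devices are borrowed. Correcting a unitary so that its $\K_1$-class vanishes, and cutting off a unitary path along a quasicentral approximate unit, are ideas from \cite{TW}, 1.13 and 2.5 (see also \cite{DW}). Passing from two UHF algebras to $\Zh$ is Winter's localisation technique (\cite{Wi2}, \cite{RW}). Extensions by $\Wh$ were studied by Lin and Ng (\cite{LN}). Dividing a classification problem into a tracial and a $\KK$-theoretic part is the strategy of \cite{CGSTW} and \cite{S}. There it is implemented by the trace-kernel extension of the target algebra, whereas we tensor with one fixed extension.

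\section{Almost surjective inclusions}

We begin with a weak form of the hypothesis in Elliott's one-sided intertwining argument (cf.\ \cite{R1}, Proposition 2.3.5). It asks for contractions rather than unitaries, and is therefore insensitive to stabilisation.

\bn\label{notation}
{\sc Notation:} Ideals are closed and two-sided, and tensor products are minimal. We write $B^+$ for $B$ with a new unit adjoined, and $\Uh_0(\,\cdot\,)$ for the identity component of the unitary group. Approximate unitary (a.u.) equivalence, denoted by $\au$, refers to unitaries in the multiplier algebra $\Mh(\,\cdot\,)$ of the target. Given two or more tensor factors, we identify an algebra with its image under a map such as $a\mapsto a\otimes\be$ when no confusion can arise.

We put $B_\infty=\prod_\N B/\bigoplus_\N B$ and regard $B$ as the subalgebra of constant sequences. If $C$ is nuclear, there is a canonical $*$-homomorphism $B_\infty\otimes C\to(B\otimes C)_\infty$. If $J$ is an ideal of $B$, then $B_\infty/J_\infty=(B/J)_\infty$.

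By an \emph{inclusion} $A\subset B$ we always mean a pair of separable $C^*$-algebras such that $A$ contains an approximate unit of $B$. Every approximate unit of $A$ is then one of $B$. A nondegenerate embedding $\varphi:A\to B$ is identified with the inclusion $\varphi(A)\subset B$.

\bn\label{quasicentral}
The following consequence of the existence of quasicentral approximate units is well known.

\smallskip
\begin{stmt}{Lemma}
Let $A\subset B$ be an inclusion and $J$ an ideal of $B$ such that $I=A\cap J$ contains an approximate unit of $J$. If $S\subset A_\infty$ and $T\subset J_\infty$ are separable, there is a positive contraction $e\in I_\infty$ which commutes with $S$ and satisfies $et=te=t$ for all $t\in T$.
\end{stmt}

\begin{nproof}
Choose dense sequences in $S$ and $T$, and representatives $(s_{j,n})_n$ in $\prod A$ and $(t_{j,n})_n$ in $\prod J$ for their terms. From an approximate unit of $I$ which is quasicentral for $A$, pick $e_n$ such that $[e_n,s_{j,n}]$, $e_nt_{j,n}-t_{j,n}$ and $t_{j,n}e_n-t_{j,n}$ have norm less than $1/n$ for $j\le n$. Let $e$ be the class of $(e_n)_n$.
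\end{nproof}

\bn\label{def}
\begin{stmt}{Definition}
An inclusion $A\subset B$ is almost surjective if, for all finite subsets $F\subset A$ and $G\subset B$ and every $\varepsilon>0$, there is a contraction $v\in B$ such that
\begin{equation}\label{as}
\|[v,a]\|,\quad \|v^*va-a\|,\quad \|vv^*a-a\|,\quad \dist(v^*bv,A)\quad<\ \varepsilon
\end{equation}
for all $a\in F$ and $b\in G$.
\end{stmt}

\smallskip
Since $v$ is a contraction, it is enough to consider $F$ and $G$ contained in given subsets of $A$ and $B$ with dense linear span.

\bn\label{saturate}
\begin{stmt}{Lemma}
Let $A\subset B$ be almost surjective, and let $S\subset A_\infty$ and $T\subset B_\infty$ be separable $C^*$-subalgebras. Then there is a contraction $v\in B_\infty\cap S'$ with
\[
v^*vs=vv^*s=s\quad(s\in S)\qquad\mbox{and}\qquad v^*Tv\subset A_\infty .
\]
Conversely, an inclusion admitting such a $v$ for $S=A$ and $T=B$ is almost surjective.
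\end{stmt}

\begin{nproof}
With representatives as in the proof of Lemma \ref{quasicentral}, choose $v_n$ satisfying \eqref{as} for $F=\{s_{j,n}\mid j\le n\}$, $G=\{t_{j,n}\mid j\le n\}$ and $\varepsilon=1/n$. For the converse, take a late term of a sequence of contractions representing $v$.
\end{nproof}

\bn\label{basic}
\begin{stmt}{Proposition}
Let $A\subset B$ be an inclusion.
\begin{itemize}
\item[(i)] If the inclusion map is a.u.\ equivalent to an isomorphism, then $A\subset B$ is almost surjective.
\item[(ii)] If $A\subset B$ is almost surjective, then so is $A\otimes C\subset B\otimes C$ for every separable $C^*$-algebra $C$.
\item[(iii)] If $A\otimes\Kh\subset B\otimes\Kh$ is almost surjective, then so is $A\subset B$.
\end{itemize}
\end{stmt}

\begin{nproof}
(i) Let $\theta$ be the isomorphism, and let $F$, $G$ and $\varepsilon$ be given. Choose a unitary $u\in\Mh(B)$ with $\|uau^*-\theta(a)\|<\varepsilon/2$ for $a\in F$. Then choose a unitary $w\in\Mh(B)$ with $\|waw^*-\theta(a)\|<\varepsilon/2$ for $a\in F\cup\theta^{-1}(uGu^*)$. The unitary $z=u^*w$ satisfies
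\[
\|zaz^*-a\|<\varepsilon\quad(a\in F),\qquad \|z^*bz-\theta^{-1}(ubu^*)\|<\varepsilon\quad(b\in G).
\]
Take $v=ze$, with $e$ far enough out in an approximate unit of $B$.

(ii) It suffices to test elementary tensors. For these one may use $v\otimes e$, with $v$ as in \eqref{as} and $e$ from an approximate unit of $C$.

(iii) Let $v\in(B\otimes\Kh)_\infty$ be given by Lemma \ref{saturate} for $S=A\otimes\Kh$ and $T=B\otimes\Kh$. Put $p=\be\otimes e_{11}$ and $v_0=pvp\in(B\otimes e_{11})_\infty$. For $a\in A\otimes e_{11}$ we have $va=av$ and $pa=ap=a$, whence $v_0a=av_0=va$; taking adjoints gives $v_0^*a=av_0^*=v^*a$. Thus $v_0^*v_0a=v^*av=a$, and likewise $v_0v_0^*a=a$. Finally, $v_0^*bv_0=pv^*bvp\in(A\otimes e_{11})_\infty$ for $b\in B\otimes e_{11}$.
\end{nproof}

\bn\label{transfer}
The next lemma lets us move from one tensor factor to another.

\smallskip
\begin{stmt}{Lemma}
Let $A\subset B$ be an inclusion, $\Dh$ a strongly self-absorbing $C^*$-algebra, and $C$ a separable unital nuclear $C^*$-algebra with a unital $*$-homomorphism $C\to\Dh_\infty$. Suppose that $A\otimes C\subset B\otimes C$ satisfies the condition of Definition \ref{def} for all finite $F\subset A\otimes\be$ and $G\subset B\otimes\be$. Then $A\otimes\Dh\subset B\otimes\Dh$ is almost surjective.
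\end{stmt}

\begin{nproof}
As $C$ is nuclear, we obtain a $*$-homomorphism $B\otimes C\to(B\otimes\Dh)_\infty$ which sends $b\otimes\be$ to $b\otimes\be$ and $A\otimes C$ into $(A\otimes\Dh)_\infty$. Apply it to a contraction satisfying \eqref{as}, lift the result to a sequence of contractions, and take a late term. This shows that the hypothesis holds with $\Dh$ in place of $C$.

By \cite{TW}, Corollary 1.11, we may identify $\Dh$ with $\Dh^{\otimes\infty}$. It suffices to verify \eqref{as} for finitely many elements $a\otimes d$ and $b\otimes d$, where the $d$ are contractions in the first $k$ tensor factors. Choose $v\in B\otimes\Dh$ which works for the corresponding elements $a\otimes\be$ and $b\otimes\be$, and place its second leg in the $(k+1)$-st factor. It then commutes with each $\be\otimes d$, so it has the required properties.
\end{nproof}

\section{Unitaries and intertwinings}

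At the cost of a tensor factor $\Zh$, the contractions of Definition \ref{def} can be replaced by unitaries which are homotopic to $\be$ in a relative commutant. We prove this for an inclusion of ideals, since that is the form needed for extensions.

\bn\label{jiang}
By a theorem of Jiang, a unitary in a unital $\Zh$-stable $C^*$-algebra is homotopic to $\be$ whenever its $\K_1$-class vanishes (\cite{J}; see also \cite{CGSTW}, Section 4.2). We need just one instance. Let $g_1,g_2$ be the canonical generators of the full group $C^*$-algebra $C^*(\F_2)$, and put $c=g_1g_2^*g_1^*g_2$. We fix a continuous path of unitaries
\[
p:[0,1]\to C^*(\F_2)\otimes\Zh\qquad\mbox{with}\qquad p(0)=\be,\quad p(1)=c\otimes\be .
\]

\bn\label{key}
\begin{stmt}{Lemma}
Let $A\subset B$ be an inclusion, $J$ an ideal of $B$ and $I=A\cap J$. Suppose that $I\subset J$ is an almost surjective inclusion. Then, for any separable $C^*$-subalgebras $S\subset A_\infty$ and $T\subset J_\infty$, there is
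\[
u\in\Uh_0\big(((J_\infty\cap S')\otimes\Zh)^+\big)\qquad\mbox{with}\qquad u^*(T\otimes\Zh)u\subset I_\infty\otimes\Zh .
\]
\end{stmt}

\begin{nproof}
Choose $e\in I_\infty$ as in Lemma \ref{quasicentral} and put $S_0=C^*(e,eS)\subset I_\infty$. We apply Lemma \ref{saturate} to $I\subset J$ twice, first with $S_0$ and $T$ to obtain $v$, and then with $S_0$ and $C^*(v)$ to obtain $w$. So $v,w\in J_\infty\cap S_0'$ are contractions such that
\begin{equation}\label{vw}
v^*ve=vv^*e=w^*we=ww^*e=e,
\end{equation}
$v^*Tv\subset I_\infty$, and $y:=w^*vw\in I_\infty$. The element $x:=vy^*=vw^*v^*w$ is then a commutator which still moves $T$ into $I_\infty$:
\begin{equation}\label{x}
x^*Tx=y(v^*Tv)y^*\subset I_\infty .
\end{equation}

The element $e$ is central in $C^*(e,v,w)$; let $H$ be the ideal it generates there. By \eqref{vw}, $v$ and $w$ define unitary multipliers of $H$, and these commute with $e$. Hence there is a $*$-homomorphism
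\[
\pi:\Ch_0((0,1])\otimes C^*(\F_2)\to H\subset J_\infty,\qquad \pi(h\otimes g)=h(e)\,g(v,w).
\]
Here $g$ is a word in $g_1,g_2$ and their adjoints, and $g(v,w)$ is the same word in $v,w$. If $s\in S$, then $h(e)s=sh(e)$ lies in $S_0$, so
\[
h(e)g(v,w)s=g(v,w)h(e)s=h(e)s\,g(v,w)=s\,h(e)g(v,w).
\]
Thus $\pi$ takes values in $J_\infty\cap S'$.

For $t\in[0,1]$ define $f_t\in\Ch_0((0,1],C^*(\F_2)\otimes\Zh)$ by $f_t(r)=p(tr)-\be$. Then
\[
u_t:=\be+(\pi\otimes\id_\Zh)(f_t)
\]
is a continuous path of unitaries in $((J_\infty\cap S')\otimes\Zh)^+$ with $u_0=\be$. Set $u=u_1$.

Let $z\in T\otimes\Zh$. Since $e$ acts as a unit on $T$, we have $z(h(e)\otimes\be)=h(1)z$ for $h\in\Ch_0((0,1])$. Therefore $z\,(\pi\otimes\id_\Zh)(f)=0$ whenever $f(1)=0$. The functions $f_1$ and $r\mapsto r(c-\be)\otimes\be$ agree at $1$, and so
\[
zu=z+z\big((ex-e)\otimes\be\big)=z(x\otimes\be).
\]
Applying this to $z^*$ gives $u^*z=(x^*\otimes\be)z$. Hence $u^*zu=(x^*\otimes\be)z(x\otimes\be)$, which belongs to $I_\infty\otimes\Zh$ by \eqref{x}.
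\end{nproof}

\bn\label{intertwine}
\begin{stmt}{Theorem}
Let $A\subset B$ be almost surjective. Then there are an isomorphism $\theta:A\otimes\Zh\to B\otimes\Zh$ and a continuous path $(u_t)_{t\ge0}$ of unitaries in $(B\otimes\Zh)^+$ such that $u_0=\be$ and $u_tau_t^*\to\theta(a)$ as $t\to\infty$, for all $a\in A\otimes\Zh$.
\end{stmt}

\begin{nproof}
We claim that for finite sets $F\subset A\otimes\Zh$ and $G\subset B\otimes\Zh$ and for $\varepsilon>0$ there is a continuous path $(z_t)_{t\in[0,1]}$ of unitaries in $(B\otimes\Zh)^+$ with
\[
z_0=\be,\qquad\|[z_t,a]\|<\varepsilon,\qquad\dist(z_1^*bz_1,A\otimes\Zh)<\varepsilon
\]
for all $t$, $a\in F$ and $b\in G$. By the last paragraph of the proof of Lemma \ref{transfer} we may assume that $F\subset A\otimes\be$ and $G\subset B\otimes\be$. Apply Lemma \ref{key} with $J=T=B$ and $S=A$. Up to a scalar, the resulting unitary is a product $\exp(ih_1)\cdots\exp(ih_m)$ with self-adjoint $h_j\in(B_\infty\cap A')\otimes\Zh$. Represent the image of $h_j$ in $(B\otimes\Zh)_\infty$ by a bounded sequence $(h_{j,n})_n$ of self-adjoint elements. For large $n$, the path $z_t=\exp(ith_{1,n})\cdots\exp(ith_{m,n})$ proves the claim.

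The rest is the usual intertwining. Let $(a_j)$ and $(b_j)$ be dense sequences in $A\otimes\Zh$ and $B\otimes\Zh$. By the claim we can inductively choose paths $z^{(n)}$ starting at $\be$ and elements $a_{j,n}\in A\otimes\Zh$, $j\le n$, such that, with $U_0=\be$ and $U_n=U_{n-1}z^{(n)}_1$,
\[
\|U_n^*b_jU_n-a_{j,n}\|<2^{-n}\quad(j\le n),
\]
and such that $\|[z^{(n)}_t,a]\|<2^{-n}$ for all $t$ and all $a$ in $\{a_j\mid j\le n\}\cup\{a_{j,m}\mid j\le m<n\}$. Put $u_{n-1+t}=U_{n-1}z^{(n)}_t$ for $t\in[0,1]$. Then $\theta(a)=\lim_tu_tau_t^*$ exists for each $a=a_j$, hence for all $a$, and defines an isometric $*$-homomorphism. Since $\|\theta(a_{j,n})-b_j\|\le2^{1-n}$, it is onto.
\end{nproof}

\bn\label{remove-Z}
\begin{stmt}{Corollary}
Let $\varphi:A\to B$ be a nondegenerate embedding between separable $\Zh$-stable $C^*$-algebras. If $\varphi\otimes\id_\Zh$ is almost surjective, then $\varphi$ is a.u.\ equivalent to an isomorphism.
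\end{stmt}

\begin{nproof}
Since $\Zh\otimes\Zh\cong\Zh$, Theorem \ref{intertwine} gives an isomorphism $\theta\au\varphi\otimes\id_\Zh$. By \cite{TW}, Theorem 2.2, there are isomorphisms $\alpha:A\to A\otimes\Zh$ and $\beta:B\to B\otimes\Zh$ which are a.u.\ equivalent to the first factor embeddings. The map $\varphi\otimes\id_\Zh$ extends unitally to the multiplier algebras, so
\[
\beta\circ\varphi\au\varphi\otimes\be\au(\varphi\otimes\id_\Zh)\circ\alpha\au\theta\circ\alpha .
\]
Thus $\varphi\au\beta^{-1}\circ\theta\circ\alpha$.
\end{nproof}

\section{Extensions}

We now prove a five lemma for almost surjectivity. For the inclusion $A\subset A\otimes\Dh$ it amounts, apart from the extra factor $\Zh$, to Theorem 4.3 of \cite{TW}.

\bn\label{commutant}
The first step is a relative version of \cite{TW}, Lemma 4.2, which goes back to Kirchberg.

\smallskip
\begin{stmt}{Lemma}
Let $A\subset B$ be an inclusion, $J$ an ideal of $B$ and $q:B\to B/J$ the quotient map. The induced map $B_\infty\cap A'\to(B/J)_\infty\cap q(A)'$ is surjective.
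\end{stmt}

\begin{nproof}
Let $x\in B_\infty$ lift an element of $(B/J)_\infty\cap q(A)'$. The commutators $[x,a]$, $a\in A$, form a separable subset of $J_\infty$. By Lemma \ref{quasicentral}, applied to $B\subset B$, some $e\in J_\infty\cap B'$ acts as a unit on this set. Then $x-ex$ is another lift, and $[x-ex,a]=(\be-e)[x,a]=0$ for $a\in A$.
\end{nproof}

\bn\label{five}
\begin{stmt}{Theorem}
Let $A\subset B$ be an inclusion, $J$ an ideal of $B$ and $q:B\to B/J$ the quotient map. If $A\cap J\subset J$ and $q(A)\subset B/J$ are almost surjective inclusions, then $A\otimes\Zh\subset B\otimes\Zh$ is almost surjective.
\end{stmt}

\begin{nproof}
We shall use two unitaries. The first comes from the quotient and moves $B$ into $A$ up to an error in $J$. The second comes from the ideal and moves this error into $A$, while fixing the part that is already there.

Apply Lemma \ref{key} to $q(A)\subset B/J$, with the whole algebra as the ideal. We obtain
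\[
\bar u\in\Uh_0\big((((B/J)_\infty\cap q(A)')\otimes\Zh)^+\big)\quad\mbox{with}\quad\bar u^*((B/J)\otimes\Zh)\bar u\subset q(A)_\infty\otimes\Zh .
\]
Unitaries in the identity component lift along surjections, so by Lemma \ref{commutant} there is a unitary $u\in((B_\infty\cap A')\otimes\Zh)^+$ lifting $\bar u$. The map $B_\infty\otimes\Zh\to(B/J)_\infty\otimes\Zh$ has kernel $J_\infty\otimes\Zh$, as $\Zh$ is exact, and it takes $A_\infty\otimes\Zh$ onto $q(A)_\infty\otimes\Zh$. It follows that
\[
u^*(B\otimes\be)u\subset A_\infty\otimes\Zh+J_\infty\otimes\Zh .
\]
Let $(b_j)$ be a dense sequence in $B$. There are separable $C^*$-algebras $A\subset S\subset A_\infty$ and $T\subset J_\infty$ such that
\[
u^*(b_j\otimes\be)u\in S\otimes\Zh+T\otimes\Zh\qquad\mbox{for all }j .
\]

Now apply Lemma \ref{key} to $J$, $S$ and $T$. Let $z\in(B_\infty\otimes\Zh\otimes\Zh)^+$ be the resulting unitary, placed in the first and third tensor factors, and regard $u$ as placed in the first two. Then $z$ commutes with $S\otimes\Zh\otimes\be$, and $z^*(T\otimes\Zh\otimes\be)z\subset A_\infty\otimes\Zh\otimes\Zh$. Consequently, $U=uz$ commutes with $A\otimes\be\otimes\be$, and
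\[
U^*(B\otimes\be\otimes\be)U\subset A_\infty\otimes\Zh\otimes\Zh .
\]
Let $e\in B_\infty$ be a positive contraction acting as a unit on $B$, and let $v$ be the image of $(e\otimes\be\otimes\be)U$ in $(B\otimes\Zh\otimes\Zh)_\infty$. For $a\in A$ and $b\in B$ we have $[v,a]=0$, $v^*va=vv^*a=a$ and $v^*bv\in(A\otimes\Zh\otimes\Zh)_\infty$. Passing to a representing sequence, we see that Lemma \ref{transfer} applies with $C=\Zh\otimes\Zh\cong\Zh$ and $\Dh=\Zh$.
\end{nproof}

\section{A local-to-global principle}

In this section we show that, as far as almost surjectivity is concerned, $\Zh$ is assembled from $\Oh_\infty$ and $\Wh$. The link between the three algebras is a stably finite extension whose quotient is purely infinite.

\bn\label{W}
The Razak--Jacelon algebra $\Wh$ (\cite{Ja}) is separable, simple, nuclear, nonunital and $\KK$-equivalent to $0$. It has a unique tracial state and no unbounded densely defined traces. We use two further facts.
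\begin{itemize}
\item[(i)] If $C$ is separable, simple, unital and nuclear with a unique tracial state, then $C\otimes\Wh\cong\Wh$ (\cite{EGLN} and \cite{CE}; see also \cite{N}, Corollary 6.2). By \cite{TW}, 1.6 and 1.7, this applies to every stably finite strongly self-absorbing algebra.
\item[(ii)] $\Wh$ has continuous scale, so its corona algebra $\Mh(\Wh)/\Wh$ is simple and purely infinite (\cite{L}; cf.\ \cite{LN}).
\end{itemize}
By (ii), $\Mh(\Wh)/\Wh$ contains a unital copy of $\Oh_\infty$. Let $E\subset\Mh(\Wh)$ be its preimage. Then $E$ is separable, unital and nuclear, and there is an exact sequence
\begin{equation}\label{E}
0\to\Wh\to E\to\Oh_\infty\to0 .
\end{equation}

\bn\label{matrices}
The next proof compresses a Fredholm module to finite-dimensional subspaces, an idea familiar from Dadarlat's work on quasi-representations (cf.\ \cite{D}).

\smallskip
\begin{stmt}{Proposition}
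For each prime $p$ there is a unital $*$-homomorphism $E\to(M_{p^\infty})_\infty$.
\end{stmt}

\begin{nproof}
The sequence \eqref{E} is semisplit and its ideal is $\KK$-contractible, so $E\to\Oh_\infty$ is a $\KK$-equivalence. So is the unital map $\C\to\Oh_\infty$, and therefore also the unital map $\C\to E$. In particular, $E$ satisfies the UCT. The trace of $\Wh$ extends to a tracial state on $\Mh(\Wh)$, which is faithful because it is faithful on the essential ideal $\Wh$. A separable nuclear $C^*$-algebra which satisfies the UCT and has a faithful tracial state is quasidiagonal (\cite{TWW}). Hence $E$ is quasidiagonal.

Represent the $\KK$-inverse of $\C\to E$ by a Fredholm module. This consists of unital representations $\pi_0,\pi_1$ of $E$ on separable Hilbert spaces $H_0,H_1$ and an essentially unitary operator $V:H_0\to H_1$ of index one which intertwines them modulo compact operators. After adding a degenerate module, we may assume that $\pi_0$ is faithful and that its image contains no nonzero compact operator. After a compact perturbation of $V$, we may assume that $VV^*=\be$ and that $r=\be-V^*V$ has rank one. Then $\varrho=V^*\pi_1(\,\cdot\,)V$ is a $*$-homomorphism with $\varrho(\be)=\be-r$, and $\varrho(x)-\pi_0(x)$ is compact for every $x\in E$.

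By quasidiagonality and Voiculescu's theorem (\cite{BO}, Section 7.2) there are finite rank projections $P_n$ on $H_0$ which converge strongly to $\be$ and satisfy $\|[P_n,\pi_0(x)]\|\to0$ for $x\in E$. Since $\|P_nr-r\|\to0$, we may conjugate the $P_n$ by unitaries tending to $\be$, discard finitely many terms, and assume that $P_n\ge r$ and that $P_n$ has rank $k_n+1\ge2$. The $P_n$ asymptotically commute with each compact operator, hence with $\varrho(E)$. Therefore
\[
x\mapsto P_n\pi_0(x)P_n\qquad\mbox{and}\qquad x\mapsto P_n\varrho(x)P_n
\]
are asymptotically multiplicative sequences of unital completely positive maps, into $B(P_nH_0)\cong M_{k_n+1}$ and $B((P_n-r)H_0)\cong M_{k_n}$, respectively.

Every sufficiently large integer, and so some power of $p$, is a sum of copies of $k_n$ and $k_n+1$. The corresponding direct sums of our two maps form an asymptotically multiplicative sequence of unital completely positive maps $E\to M_{p^\infty}$.
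\end{nproof}

\bn\label{local-global}
\begin{stmt}{Theorem}
For an inclusion $A\subset B$ the following are equivalent:
\begin{itemize}
\item[(i)] $A\otimes\Zh\subset B\otimes\Zh$ is almost surjective.
\item[(ii)] $A\otimes\Oh_\infty\subset B\otimes\Oh_\infty$ and $A\otimes\Wh\subset B\otimes\Wh$ are almost surjective.
\end{itemize}
\end{stmt}

\begin{nproof}
Let $\Sh$ be the class of those separable nuclear $C^*$-algebras $C$ for which $A\otimes C\subset B\otimes C$ is almost surjective. It is clearly closed under finite direct sums, and it has the following properties.
\begin{itemize}
\item[a)] If $C\in\Sh$, then $C\otimes C'\in\Sh$ for every separable nuclear $C'$.
\item[b)] If $0\to C_0\to C\to C_1\to0$ is exact and $C_0,C_1\in\Sh$, then $C\otimes\Zh\in\Sh$.
\item[c)] If $\Dh$ is strongly self-absorbing and some unital $C\in\Sh$ maps unitally to $\Dh_\infty$, then $\Dh\in\Sh$.
\end{itemize}
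Indeed, a) is Proposition \ref{basic}(ii) and c) follows from Lemma \ref{transfer}. In b), the sequence remains exact after tensoring with $A$ or $B$, since its terms are nuclear. As $A\otimes C_1\to B\otimes C_1$ is injective, we get $(A\otimes C)\cap(B\otimes C_0)=A\otimes C_0$, and Theorem \ref{five} applies.

Since $\Oh_\infty$ and $\Wh$ are $\Zh$-stable, a) shows that (i) implies (ii).

Suppose that $\Oh_\infty,\Wh\in\Sh$. By b) and \eqref{E}, $E\otimes\Zh\in\Sh$. By Proposition \ref{matrices}, $E\otimes\Zh$ maps unitally to $(M_{p^\infty}\otimes\Zh)_\infty\cong(M_{p^\infty})_\infty$. So c) yields $M_{2^\infty},M_{3^\infty}\in\Sh$. Now consider
\[
Z_{2^\infty,3^\infty}=\{f\in\Ch([0,1],M_{2^\infty}\otimes M_{3^\infty})\mid f(0)\in M_{2^\infty}\otimes\be,\ f(1)\in\be\otimes M_{3^\infty}\}.
\]
This is an extension of $M_{2^\infty}\oplus M_{3^\infty}$ by $\Ch_0((0,1))\otimes M_{2^\infty}\otimes M_{3^\infty}$, so $Z_{2^\infty,3^\infty}\otimes\Zh\in\Sh$ by a) and b). But $Z_{2^\infty,3^\infty}$ embeds unitally into $\Zh$ (\cite{RW}, Section 3), hence so does $Z_{2^\infty,3^\infty}\otimes\Zh$. By c), $\Zh\in\Sh$.
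\end{nproof}

\bn\label{local-global-maps}
\begin{stmt}{Corollary}
For a nondegenerate embedding $\varphi:A\to B$ between separable $\Zh$-stable $C^*$-algebras the following are equivalent:
\begin{itemize}
\item[(i)] $\varphi$ is a.u.\ equivalent to an isomorphism.
\item[(ii)] $\varphi\otimes\id_{\Oh_\infty}$ and $\varphi\otimes\id_\Wh$ are a.u.\ equivalent to isomorphisms.
\item[(iii)] $\varphi\otimes\id_{\Oh_\infty\otimes\Kh}$ and $\varphi\otimes\id_{\Wh\otimes\Kh}$ are a.u.\ equivalent to isomorphisms.
\end{itemize}
\end{stmt}

\begin{nproof}
For (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii), tensor the implementing unitaries with $\be$. If (iii) holds, then $\varphi\otimes\id_{\Oh_\infty}$ and $\varphi\otimes\id_\Wh$ are almost surjective by Proposition \ref{basic}(i) and (iii). Theorem \ref{local-global} and Corollary \ref{remove-Z} now give (i).
\end{nproof}

\smallskip
Both tensor factors are needed. The embedding $\Zh\to\Zh\otimes M_{2^\infty}$ passes the test with $\Wh$, and $\Zh\to\Zh\otimes\Oh_\infty$ passes the one with $\Oh_\infty$.

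\section{$\Dh$-stability and $\K$-theory}

We return to tensorial absorption. Recall from \cite{TW}, Theorem 2.2, that a separable $C^*$-algebra $A$ is $\Dh$-stable precisely if $\id_A\otimes\be:A\to A\otimes\Dh$ is a.u.\ equivalent to an isomorphism.

\bn\label{D-stable}
\begin{stmt}{Theorem}
Let $A$ be a separable $C^*$-algebra and let $\Dh$ be strongly self-absorbing.
\begin{itemize}
\item[(i)] $A$ is $\Dh$-stable if and only if $A$ is $\Zh$-stable and both $A\otimes\Oh_\infty$ and $A\otimes\Wh$ are $\Dh$-stable.
\item[(ii)] If $\Dh$ is stably finite, then $A$ is $\Dh$-stable if and only if $A$ is $\Zh$-stable and $A\otimes\Oh_\infty$ is $\Dh$-stable.
\end{itemize}
\end{stmt}

\begin{nproof}
The conditions are necessary because $\Dh\cong\Dh\otimes\Zh$ (\cite{Wi1}). Their sufficiency in (i) is Corollary \ref{local-global-maps} for the embedding $\id_A\otimes\be:A\to A\otimes\Dh$. If $\Dh$ is stably finite, then $A\otimes\Wh$ is always $\Dh$-stable by \ref{W}(i), and (ii) follows.
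\end{nproof}

\bn\label{D-nuclear}
\begin{stmt}{Theorem}
Let $\Dh$ be a stably finite strongly self-absorbing $C^*$-algebra. A separable nuclear $C^*$-algebra $A$ is $\Dh$-stable if and only if $A$ is $\Zh$-stable and every ideal $I$ of $A$ is $\KK$-equivalent to $I\otimes\Dh$.
\end{stmt}

\begin{nproof}
By \cite{G1}, a separable nuclear $\Oh_\infty$-stable $C^*$-algebra is $\Dh$-stable if and only if each of its ideals $J$ is $\KK$-equivalent to $J\otimes\Dh$. The ideals of $A\otimes\Oh_\infty$ are the algebras $I\otimes\Oh_\infty$ with $I$ an ideal of $A$, and $I\otimes\Oh_\infty$ is $\KK$-equivalent to $I$. So the condition on the ideals of $A$ says exactly that $A\otimes\Oh_\infty$ is $\Dh$-stable. Apply Theorem \ref{D-stable}(ii).
\end{nproof}

\smallskip
For purely infinite $\Dh$ one has to add the condition that $A$ be traceless. That case follows directly from \cite{G1}, since a separable, nuclear, traceless, $\Zh$-stable algebra is $\Oh_\infty$-stable (\cite{R2}, Theorem 5.2).

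\bn\label{UHF}
For UHF algebras the criterion can be read off from $\K$-groups. The hypothesis below holds, for example, for all separable inductive limits of type I algebras.

\smallskip
\begin{stmt}{Corollary}
Let $A$ be a separable nuclear $C^*$-algebra all of whose ideals satisfy the UCT, and let $M_{\mathfrak n}$ be a UHF algebra of infinite type. Then $A$ is $M_{\mathfrak n}$-stable if and only if $A$ is $\Zh$-stable and $\K_*(I)$ is uniquely $p$-divisible for every ideal $I$ of $A$ and every prime $p$ dividing $\mathfrak n$.
\end{stmt}

\begin{nproof}
By the UCT, $I$ and $I\otimes M_{\mathfrak n}$ are $\KK$-equivalent if and only if $\K_*(I)\cong\K_*(I)\otimes\Z[1/p:p\mid\mathfrak n]$ as graded groups. This is equivalent to the divisibility condition.
\end{nproof}

\bn\label{crossed}
Hirshberg and Winter showed that $\Dh$-stability passes to crossed products by Rokhlin actions of $\Z$, of $\mathbb{R}$ and of compact groups (\cite{HW}). Theorem \ref{D-nuclear} gives a permanence property in which the action is restricted only through the ideal structure.

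\smallskip
\begin{stmt}{Corollary}
Let $\Dh$ be stably finite and strongly self-absorbing, and let a countable torsion-free amenable group $\Gamma$ act on a separable nuclear $\Dh$-stable $C^*$-algebra $A$. Suppose that every ideal of $A\rtimes\Gamma$ has the form $I\rtimes\Gamma$ for an invariant ideal $I$ of $A$. Then $(A\rtimes\Gamma)\otimes\Zh$ is $\Dh$-stable.
\end{stmt}

\begin{nproof}
An invariant ideal $I$ is $\Dh$-stable by \cite{TW}, Corollary 3.3. By Proposition \ref{basic}(i) and Theorem \ref{intertwine}, the embedding $I\to I\otimes\Dh$ becomes homotopic to an isomorphism after tensoring with $\Zh$. Since $\C\to\Zh$ is a $\KK$-equivalence, so is $I\to I\otimes\Dh$. This map is equivariant when $\Gamma$ acts trivially on $\Dh$. For torsion-free amenable groups, an equivariant $*$-homomorphism which is a $\KK$-equivalence is a $\KK^\Gamma$-equivalence (\cite{HK} and \cite{MN}, Theorem 8.5). By descent, $I\rtimes\Gamma$ is $\KK$-equivalent to $(I\rtimes\Gamma)\otimes\Dh$. Now Theorem \ref{D-nuclear} applies to $(A\rtimes\Gamma)\otimes\Zh$.
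\end{nproof}

\bn\label{examples}
{\sc Examples:} We check that Theorem \ref{D-nuclear} is sharp, taking for $\Dh$ the universal UHF algebra $\Qh$.

\smallskip\noindent
(i) \emph{$\Zh$-stability cannot be omitted.} Toms constructed a simple unital AH algebra $A$ with $\K_*(A)\cong\K_*(A\otimes\Qh)$ and $A\ncong A\otimes\Qh$ (\cite{T}). The two algebras are $\KK$-equivalent by the UCT.

\smallskip\noindent
(ii) \emph{It is not enough to test $A$ itself, or its simple subquotients.} The cone $\Ch_0((0,1])\otimes\Zh$ is contractible, but its quotient $\Zh$ is not $\Qh$-stable. Next, let $G\subset\Q^\N$ be the group generated by the finitely supported sequences and $(1,1,\ldots)$, ordered lexicographically. Being countable and totally ordered, $G$ is the ordered $\K_0$-group of a stable AF algebra $A_0$. Its nonzero order ideals are the subgroups $G_n$ of sequences whose first $n$ terms vanish, $n\ge0$, and $G_n/G_{n+1}\cong\Q$. So all simple subquotients of $A_0\otimes\Zh$ are isomorphic to $\Qh\otimes\Kh$. But $G$ has $\Z$ as a quotient group, so $A_0\otimes\Zh$ is not $\Qh$-stable.

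\smallskip\noindent
(iii) \emph{Nuclearity cannot be weakened to exactness.} Let $(C,\tau)$ be the reduced free product of $\Qh$ and $\Ch([0,1])$, formed with respect to the trace and Lebesgue measure. It is simple (\cite{Av}), exact (\cite{Dy}), and $\KK$-equivalent to the full unital free product (\cite{Ge}). Contracting the interval shows that the latter is homotopy equivalent to $\Qh$. Thus $A=C\otimes\Zh$ is simple, exact, $\Zh$-stable and $\KK$-equivalent to $A\otimes\Qh$. To see that it is not $\Qh$-stable, we use the argument by which Murray and von Neumann ruled out property $\Gamma$ for free group factors.

Let $u_1\in\Qh$ be a unitary of trace zero, and let $u_2,u_3\in\Ch([0,1])$ be the functions $e^{2\pi it}$ and $e^{4\pi it}$. Write $L^2(C,\tau)\ominus\C\be=H_1\oplus H_2$, where $H_1$ and $H_2$ are spanned by the reduced words beginning in $\Qh$ and in $\Ch([0,1])$, respectively. Then $u_1H_2u_1^*\subset H_1$, while $u_2H_1u_2^*$ and $u_3H_1u_3^*$ are orthogonal subspaces of $H_2$. Unit vectors $\xi_n\oplus\eta_n\in H_1\oplus H_2$ which are asymptotically invariant under the three conjugations would satisfy $\|\eta_n\|^2\le\|\xi_n\|^2+o(1)$ and $2\|\xi_n\|^2\le\|\eta_n\|^2+o(1)$, which is impossible. Hence, for some $\kappa>0$, the operator $\sum_j|\mathrm{Ad}\,u_j-\be|^2$ on $L^2(C,\tau)$ dominates $\kappa$ times the projection onto $H_1\oplus H_2$. This inequality persists on the Hilbert $\Zh$-module $L^2(C,\tau)\otimes\Zh$. With $\Phi=\tau\otimes\id_\Zh$ it yields
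\[
\kappa\,\|\Phi(x^*x)-\Phi(x)^*\Phi(x)\|\le\sum_{j=1}^3\|[u_j\otimes\be,x]\|^2\qquad(x\in A).
\]
If $A$ were $\Qh$-stable, it would contain an approximately central sequence of projections $p_n$ with $p_n$ equivalent to $\be-p_n$. The $\Phi(p_n)$ would have trace $1/2$ and satisfy $\|\Phi(p_n)-\Phi(p_n)^2\|\to0$. But $\Zh$ has no nontrivial projections.

\section{Classification}

For nuclear algebras, each of the two conditions in Corollary \ref{local-global-maps}(iii) is governed by a classification theorem. We recall these theorems and then combine them.

\bn\label{infinite}
The first is a consequence of Kirchberg's classification and of results of Dadarlat--Meyer and Gabe.

\smallskip
\begin{stmt}{Theorem}
Let $\psi:P\to Q$ be a $*$-homomorphism between separable, nuclear, stable, $\Oh_\infty$-stable $C^*$-algebras. Suppose that $J\mapsto\psi^{-1}(J)$ is an isomorphism of ideal lattices and that each restriction $\psi^{-1}(J)\to J$ is a $\KK$-equivalence. Then $\psi$ is a.u.\ equivalent to an isomorphism.
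\end{stmt}

\begin{nproof}
The lattice isomorphism makes $P$ and $Q$ tight $C^*$-algebras over $X=\mathrm{Prim}\,Q$, and $\psi$ is $X$-equivariant and $X$-full in the sense of \cite{G2}. By \cite{DM}, an element of $\mathrm{E}(X;P,Q)$ is invertible if its restrictions to all open subsets of $X$ are; so the class of $\psi$ is invertible. By \cite{G1}, $\mathrm{E}(X)$ and $\KK(X)$ agree on separable nuclear tight algebras over $X$, so $\KK(X;\psi)$ is invertible as well. By \cite{G2}, Theorem G, it is the class of an $X$-equivariant isomorphism $\theta$. Both $\psi$ and $\theta$ are $X$-full, nuclear and strongly $\Oh_\infty$-stable, and $\KK_{\mathrm{nuc}}(X;P,Q)=\KK(X;P,Q)$ by nuclearity. By \cite{G2}, Theorem F, they are asymptotically unitarily equivalent.
\end{nproof}

\bn\label{tracial}
Let $T(A)$ denote the cone of all lower semicontinuous traces $A_+\to[0,\infty]$, not necessarily densely finite. It is a compact Hausdorff space, and a $*$-homomorphism $\varphi:A\to B$ induces a continuous map of cones $T(\varphi):T(B)\to T(A)$ (\cite{ERS}, Section 3). Tensoring with the trace of $\Wh\otimes\Kh$ identifies $T(A)$ with $T(A\otimes\Wh\otimes\Kh)$, naturally in $A$ (cf.\ \cite{Ro}, Section 5, and \cite{OA}, Section 2).

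We quote the second theorem from the preprint \cite{OA}. The existence statement is Theorem 1.1 there, with the refinement stated after it. The uniqueness statement is the norm uniqueness theorem of \cite{OA}, applied to constant models over a one-point space.

\smallskip
\begin{stmt}{Theorem}
Let $A$ and $B$ be separable nuclear $C^*$-algebras, $P=A\otimes\Wh\otimes\Kh$ and $Q=B\otimes\Wh\otimes\Kh$. Every isomorphism of topological cones $T(Q)\to T(P)$ is induced by an isomorphism $P\to Q$, and any two $*$-homomorphisms $P\to Q$ inducing it are a.u.\ equivalent.
\end{stmt}

\bn\label{rigidity}
For unital simple algebras, the fact that the conditions below force $A\cong B$ is due to Schafhauser (\cite{S}).

\smallskip
\begin{stmt}{Theorem}
Let $A$ and $B$ be separable, nuclear, $\Zh$-stable $C^*$-algebras. A nondegenerate $*$-homomorphism $\varphi:A\to B$ is a.u.\ equivalent to an isomorphism if and only if
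\begin{itemize}
\item[(i)] $T(\varphi):T(B)\to T(A)$ is bijective, and
\item[(ii)] for every ideal $J$ of $B$, the restriction $\varphi^{-1}(J)\to J$ of $\varphi$ is a $\KK$-equivalence.
\end{itemize}
\end{stmt}

\begin{nproof}
Assume (i) and (ii). For an ideal $J$, let $\tau_J$ be the trace which is $0$ on $J_+$ and $\infty$ elsewhere. These traces are exactly the solutions of $\tau+\tau=\tau$, so the additive bijection $T(\varphi)$ restricts to a bijection between them. As $\tau_J\circ\varphi=\tau_{\varphi^{-1}(J)}$, the map $J\mapsto\varphi^{-1}(J)$ is bijective. It preserves intersections, so it is a lattice isomorphism. In particular $\varphi^{-1}(0)=0$, i.e., $\varphi$ is injective.

Tensoring with $\Oh_\infty\otimes\Kh$ changes neither ideal lattices nor $\KK$-classes. Therefore $\varphi\otimes\id_{\Oh_\infty\otimes\Kh}$ is a.u.\ equivalent to an isomorphism by Theorem \ref{infinite}. The map $T(\varphi)$ is a continuous bijection of compact Hausdorff spaces, hence an isomorphism of topological cones. So $\varphi\otimes\id_{\Wh\otimes\Kh}$ is a.u.\ equivalent to an isomorphism by Theorem \ref{tracial}. Corollary \ref{local-global-maps} shows that the same is true of $\varphi$.

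Conversely, suppose that $\varphi$ is a.u.\ equivalent to an isomorphism. Then $\varphi$ is injective. By lower semicontinuity, a.u.\ equivalent maps agree on traces, which gives (i). Proposition \ref{basic}(i) and Theorem \ref{intertwine} provide a unitary path $(u_t)_{t\ge0}$, starting at $\be$, such that $\mathrm{Ad}\,u_t\circ(\varphi\otimes\id_\Zh)$ converges pointwise to an isomorphism $\theta$. Conjugation by $u_t$ preserves the norm modulo $J\otimes\Zh$, so
\[
\theta^{-1}(J\otimes\Zh)=(\varphi\otimes\id_\Zh)^{-1}(J\otimes\Zh)=\varphi^{-1}(J)\otimes\Zh .
\]
Thus the restriction $\varphi^{-1}(J)\otimes\Zh\to J\otimes\Zh$ of $\varphi\otimes\id_\Zh$ is homotopic to an isomorphism. Since $\C\to\Zh$ is a $\KK$-equivalence, (ii) follows.
\end{nproof}

\bn
Finally, let $\Dh_1$ and $\Dh_2$ be stably finite and strongly self-absorbing, with $\Dh_1\otimes\Oh_\infty\cong\Dh_2\otimes\Oh_\infty$. By Theorem \ref{D-stable} each absorbs the other, so $\Dh_1\cong\Dh_2$; this also follows from \cite{S}. Thus $\Dh\mapsto\Dh\otimes\Oh_\infty$ maps the stably finite strongly self-absorbing algebras injectively to the purely infinite ones. Our arguments do not determine the range of this map. If the list of examples in \cite{TW} is complete, the following has a positive answer.

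\smallskip\noindent
{\sc Question:} Is every purely infinite strongly self-absorbing $C^*$-algebra other than $\Oh_2$ of the form $\Dh\otimes\Oh_\infty$, with $\Dh$ stably finite and strongly self-absorbing?

\end{document}
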